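\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{condition}[thm]{Condition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\ep}{\varepsilon}
\newcommand{\del}{\delta}
\newcommand{\om}{\omega}
\newcommand{\sig}{\sigma}
\numberwithin{equation}{section}

\begin{document}

\title{Rank bounds for traces of Cauchy matrices evaluated at arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q=p^n$, with $p$ fixed and $n$ prime. We prove that every $m\times m$ submatrix of $(\Tr(1/(a-b)))_{a,b\in\F_q}$ has rank at least $\lfloor m\,p^{-O(\sqrt n\log n)}\rfloor$, and that the same holds for a general class of rational kernels. This gives explicit matrices over any fixed finite field in which every submatrix has full rank up to a factor $q^{o(1)}$. It also proves the Ramsey-theoretic form of the Paley graph conjecture for Kloosterman fractions in fixed characteristic, with a bound close to that of Frankl and Wilson. For composite $n$ the rank bound holds as soon as $m$ is slightly larger than the largest proper subfield. The proof separates the Frobenius conjugates of a Cauchy matrix by means of multipliers of rank two.
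\end{abstract}

\maketitle

\section{Introduction}

Let $q=p^n$, let $\Tr$ be the trace from $\F_q$ to $\F_p$, and put $\psi(x)=\exp(2\pi i\Tr(x)/p)$. Weil's estimate for Kloosterman sums \cite{Wei48} shows that for disjoint sets $A,B\subset\F_q$ and coefficients of modulus at most $1$,
\begin{equation}\label{Weil}
\Bigl|\sum_{a\in A}\sum_{b\in B}\alpha_a\beta_b\,\psi\Bigl(\frac1{a-b}\Bigr)\Bigr|\le 2\,(q|A||B|)^{1/2}.
\end{equation}
This says nothing once $|A||B|\le 4q$. When $n$ is even the threshold is the correct one, because of the subfield of order $q^{1/2}$. In the absence of large subfields one expects a nontrivial bound whenever $|A|,|B|\ge q^\ep$. This is the additive counterpart of the Paley graph conjecture, and the analogy is closest for $p=2$, where $\psi$ plays the role of the Legendre symbol. The Ramsey-theoretic form of the problem is to show that the matrix $\Tr(1/(a-b))$ has no constant submatrix of side $q^\ep$.

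There is a second question about the same matrix. Every square submatrix of a Cauchy matrix $1/(a-b)$ is nonsingular, but its entries lie in a field that is at least as large as the matrix. Over a fixed finite field one may ask for an explicit $N\times N$ matrix in which every $m\times m$ submatrix has rank at least $\lfloor mN^{-o(1)}\rfloor$. Random matrices have this property, but we know of no earlier explicit example.

In this paper we answer both questions in every fixed characteristic. We show that taking the trace of a Cauchy matrix lowers the rank of a submatrix by at most a factor $p^{O(\sqrt n\log n)}$, unless the submatrix is not much larger than a proper subfield.

\subsection{Statement of the main theorem}

All that we require of the kernel is a simple pole along the diagonal, and no other finite poles. Some pole is needed, since $\Tr(ab)$ has rank $n$.

\begin{condition}[$\del$-admissible]\label{cond}
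A rational function $f\in\F_q(X,Y)$ is $\del$-admissible if
\[ f(X,Y)=\frac{F(X,Y)}{X-Y},\]
where $F\in\F_q[X,Y]$ has degree at most $\del$ in each variable and $F(X,X)$ is not the zero polynomial.
\end{condition}

For $A,B\subset\F_q$ let $T_f(A,B)$ be the matrix over $\F_p$ with entries $\Tr f(a,b)$, where $a\in A$ and $b\in B$. Entries with $a=b$ may be assigned arbitrarily.

\begin{thm}\label{thm_main}
Fix a prime $p$ and an integer $\del\ge0$. There is a constant $C=C(p,\del)$ with the following property. Let $n\ge2$, let $q=p^n$, and let $d$ be the largest proper divisor of $n$. Let $f$ be $\del$-admissible, and let $A,B\subset\F_q$ satisfy
\begin{equation}\label{hyp}
m:=\min(|A|,|B|)\ge p^{\,d+C\sqrt n\log n}.
\end{equation}
Then
\[ \rk T_f(A,B)\ge m\,p^{-C\sqrt n\log n}.\]
\end{thm}

The term $d$ in (\ref{hyp}) cannot be reduced. Indeed, let $\theta\in\F_q^\times$ have trace zero to $\F_{p^d}$. Then $\Tr(1/(a-b))=0$ for all distinct $a,b\in\theta^{-1}\F_{p^d}$.

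\subsection{The strength of Theorem \ref{thm_main}: three consequences}

We first take $n$ prime, so that $d=1$.

\begin{cor}\label{cor_matrix}
Fix a prime $p$. For every $N\ge16$ there is an explicit $N\times N$ matrix over $\F_p$ in which every $m\times m$ submatrix has rank at least
\[ \bigl\lfloor m\exp\bigl(-O_p(\sqrt{\log N}\log\log N)\bigr)\bigr\rfloor.\]
\end{cor}

Next let $\Gamma_n$ be the graph on $\F_{2^n}$ in which distinct $a,b$ are joined when $\Tr(1/(a+b))=0$. We determine its clique number, for every $n$, up to a factor $q^{o(1)}$.

\begin{cor}\label{cor_Ramsey}
Let $d$ be the largest proper divisor of $n\ge2$. The graph $\Gamma_n$ contains a clique of size $2^d$. Neither $\Gamma_n$ nor its complement contains a complete bipartite graph with both parts of size at least $2^{d+C\sqrt n\log n}$, where $C$ is absolute. In particular, when $n$ is prime, all cliques and independent sets in $\Gamma_n$ have size $2^{O(\sqrt n\log n)}$.
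\end{cor}

Finally we return to the sum in (\ref{Weil}).

\begin{cor}\label{cor_sum}
There is a constant $C=C(p,\del)$ such that the following holds. Let $n$ be prime, let $f$ be $\del$-admissible, and let $A,B\subset\F_q$ be disjoint sets of size at least $p^{C\sqrt n\log n}$. Then for all coefficients of modulus at most $1$,
\[ \Bigl|\sum_{a\in A}\sum_{b\in B}\alpha_a\beta_b\,\psi(f(a,b))\Bigr|\le\bigl(1-p^{-C\sqrt n\log n}\bigr)|A||B|.\]
\end{cor}

We emphasize that this is far from a power saving. The quantitative form of the Paley graph conjecture remains open for these kernels. Our method also gives nothing for prime fields, or for multiplicative characters.

\subsection{Overview of earlier work}\label{sec_lit}

\subsubsection{Paley graphs}
For the Legendre symbol $\chi$ modulo a prime $p$, the Paley graph conjecture predicts a power saving in $\sum_{a\in A}\sum_{b\in B}\chi(a-b)$ whenever $|A|,|B|\ge p^\ep$. See Chor and Goldreich \cite{CG88} for its role in the theory of weak random sources. Even its consequence for cliques is open. Hanson and Petridis \cite{HP21} used Stepanov's method to bound the clique number of the Paley graph by $\sqrt{p/2}+1$, and the recent preprint \cite{Pal26} obtains $O(p^{2/5})$. For certain polynomial kernels and additive characters, cancellation below the square-root threshold goes back to Bourgain \cite{Bou05}. Lewko \cite{Lew26} has reached sets of size $p^{1/3+\ep}$ for the kernel $ab+a^2b^2$.

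In characteristic two, Thomason \cite{Tho16} introduced a Paley-like structure by means of the kernel $(XY+X+c)/(X+Y)$, where $\Tr c=1$. For odd $n$ this kernel defines a tournament. It is $1$-admissible, so for odd primes $n$ Theorem \ref{thm_main} bounds the transitive subtournaments by $2^{O(\sqrt n\log n)}$.

\subsubsection{Explicit Ramsey graphs}
The graphs of Frankl and Wilson \cite{FW81} on $N$ vertices have no clique or independent set larger than $\exp(O(\sqrt{\log N\log\log N}))$, but their argument does not treat bipartite subgraphs. Corollary \ref{cor_Ramsey} does treat them, and is weaker by a factor $\sqrt{\log\log N}$ in the exponent. Far stronger bipartite Ramsey graphs have been assembled from randomness extractors \cite{BRSW12,CZ19}, and Li \cite{Li23} attains $(\log N)^{O(1)}$. The interest of Corollary \ref{cor_Ramsey} is that it concerns a graph defined by a single rational function.

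\subsubsection{Ranks of submatrices}
A Ramsey bound by itself yields only a logarithmic lower bound for ranks (see \S\ref{sec_Fourier}). Matrices whose submatrices have large rank are used in lower bounds for branching programs \cite{BRS93,BJS01}. There one uses the fact that in odd characteristic an $m\times m$ submatrix of the $N\times N$ Sylvester matrix has rank at least $m^2/N$, which is trivial for $m\le N^{1/2}$. Shokrollahi, Spielman and Stemann \cite{SSS97} used algebraic-geometric codes over fixed fields to handle submatrices whose size is proportional to $N$.

\subsubsection{Sources of the tools}
We treat distant Frobenius powers of a variable as if they were independent, as in the method of Stepanov and Bombieri \cite{Bom74}. Entrywise multiplication by $a-b$ is a displacement operator, in the sense of the theory begun by Kailath, Kung and Morf \cite{KKM79}. The proof of Proposition \ref{prop_mult} adapts Petridis's proof of Pl\"unnecke's inequality \cite{Pet12} to subspaces; for linear versions of that inequality see Lecouvey \cite{Lec14}. Dissociated sets are a standard device \cite{TV06}. Apart from the theorems of B\'ezout and Lucas, everything needed for Theorem \ref{thm_main} is proved below.

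\subsection{Outline of the paper}
In \S\ref{sec_method} we describe the argument informally. In \S\ref{sec_prelim} we record facts about partial traces and plane curves, and in \S\ref{sec_relations} we count field elements whose conjugates satisfy several algebraic relations. The proof of Theorem \ref{thm_main} begins in \S\ref{sec_init}, where we select a set of rows, and continues in \S\ref{sec_mult}, where we select the multipliers. We finish it in \S\ref{sec_conclude} and then deduce the corollaries. The appendix \S\ref{sec_appendix} contains two comparisons.

\subsection{Notation}
Let $k=\overline{\F}_p$. For $a\in\F_q$ and $i\in\Z$ we write $a_i=a^{p^i}$, which depends only on $i$ modulo $n$. A matrix is a function $M:A\times B\to k$, and $\col M\subset k^A$ is the span of its columns. \emph{Products of matrices are always entrywise}, so that $\rk(MM')\le\rk M\cdot\rk M'$. For disjoint $A,B$ we define the matrices
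\[ z_i(a,b)=(a-b)^{p^i}=a_i-b_i,\qquad f_i(a,b)=f(a,b)^{p^i},\qquad T=T_f(A,B)=\sum_{i=0}^{n-1}f_i.\]
We call $z_i$ the \emph{multiplier} at position $i$. It has rank at most $2$.

For subspaces $U,V\subset k^A$, the span of all pointwise products is $UV$. We let $\Pcal_e\subset k^A$ be the span of $1,a,\dots,a^e$. The bidegree of $G\in k[X,Y]$ is $(\deg_XG,\deg_YG)$. For $\om\in\R/n\Z$, the distance from $\om$ to $0$ is $\|\om\|$. Implied constants, and the meaning of ``$n$ is large'', depend only on $p$ and $\del$.

\section{Method of proof: an informal account}\label{sec_method}

The multiplier $z_\mu$ clears the denominators of $f_u,f_{u+1},\dots,f_\mu$ simultaneously. It turns their sum into a polynomial in $a_u,b_u$ of degree about $p^{\mu-u}$, and hence into a matrix of rank $O(p^{\mu-u})$. Suppose that we place multipliers around $\Z/n\Z$, leaving one long gap from $0$ to $L$ and otherwise only gaps of length about $\sqrt n$. If $\Pi$ is their product, then
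\[ \Pi T=\Pi\sum_{0\le i<L}f_i+\bigl(\text{a matrix of rank }p^{O(\sqrt n)}\bigr).\]
Because of the pole of $f$, the matrix $z_0z_L\sum_{i<L}f_i$ really has rank about $p^L$. If each further multiplier lowers this rank by at most a constant factor, then $\Pi T$ has rank at least $p^{L-O(\sqrt n)}$. Since $\rk\Pi\le2^{O(\sqrt n)}$, the same is true of $T$.

Now suppose that $z_vM$ has much smaller rank than $M$. Then $\col M$ is almost invariant under multiplication by $a_v$. In our situation $\col M$ also grows slowly under multiplication by powers of $a$. In \S\ref{sec_mult} we show that if this happens at many consecutive positions, then there is an algebraic relation $G(a,a_v)=0$ on a substantial part of $A$.

Such relations do occur, for example on the set of solutions of $a_v=\phi(a)$ with $\phi$ a polynomial of moderate degree. A relation of degree $p^h$ can spoil about $L-h$ consecutive positions. It then forces a second long gap, whose contribution competes with the main one. We show in \S\S\ref{sec_relations}--\ref{sec_init} that relations of low degree are scarce: otherwise they could be composed to give an equation of low degree for $a$ alone. We therefore deal with the longest gaps first, while few multipliers have been used and little rank has been lost. Each such gap is then absorbed into the main term.

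\section{Preliminaries}\label{sec_prelim}

\subsection{Partial traces}
In this subsection $f$ is $\del$-admissible and $A,B$ are disjoint.

\begin{lemma}\label{lemma_clear}
Let $u\le u'\le\mu$. Every column of $z_\mu\sum_{i=u}^{u'}f_i$ is a polynomial in $a_u$ of degree at most $(\del+1)p^{\mu-u}$. In particular this matrix has rank at most $(\del+2)p^{\mu-u}$.
\end{lemma}

\begin{proof}
We have $z_\mu f_i=F(a,b)^{p^i}(a_u-b_u)^{p^{\mu-u}-p^{i-u}}$, and $F(a,b)^{p^i}$ is a polynomial in $a_u,b_u$ of degree at most $\del p^{i-u}$ in $a_u$.
\end{proof}

The next lemma is the only place where we use that $F(X,X)\ne0$. Its proof is given in \S\ref{sec_tech}.

\begin{lemma}\label{lemma_main_term}
Let $L\ge2$, let $D=p^L$, and suppose that $|A|,|B|>(\del+2)D$. Then the matrix
\[ P=z_0z_L\sum_{i=0}^{L-1}f_i\]
satisfies $\col P\subset\Pcal_{(\del+2)D}$ and $\rk P\ge p^{L-1}$.
\end{lemma}

\subsection{Plane curves}\label{sec_curves}
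By B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$, coprime polynomials of bidegrees at most $(e_1,e_2)$ and $(e_1',e_2')$ have at most $e_1e_2'+e_2e_1'$ common zeros. Next let $G\neq0$ have bidegree at most $(e_1,e_2)$. On the zero set of $G$, the polynomials of bidegree at most $(D_1,D_2)$ span a space of dimension at most
\begin{equation}\label{dim_curve}
e_1(D_2+1)+e_2(D_1+1).
\end{equation}
This follows on factoring out the multiples of $G$.

Call an irreducible $G\in k[X,Y]$ \emph{slanted} if it involves both variables, and define its \emph{slope} by
\[ \lambda(G)=\deg_XG/\deg_YG.\]
If $(\xi,\eta)$ is a generic point of the curve $G=0$, then $\xi$ and $\eta$ are transcendental over $k$. For every finite extension $E$ of $k(\xi,\eta)$ we have
\begin{equation}\label{slope}
\lambda(G)=[E:k(\eta)]\,/\,[E:k(\xi)].
\end{equation}
Suppose that $G,G'$ are slanted and that $G$ divides $G'(X,Y^p)$. Then $(\xi,\eta^p)$ is a generic point of $G'=0$, and so
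\begin{equation}\label{slope_p}
\lambda(G')=p\,\lambda(G).
\end{equation}

\section{Relations between Frobenius conjugates}\label{sec_relations}

A \emph{relation} is a pair $(v,G)$ with $v\in\Z$ and $G$ slanted. An element $a\in\F_q$ \emph{satisfies} it if $G(a,a_v)=0$. The \emph{offset} of the relation is
\[ \om(v,G)=v-\log_p\lambda(G)\in\R/n\Z.\]
The relations $(v,Y-X^{p^v})$, which all elements satisfy, have offset zero.

Let $G^{[u]}$ be obtained by raising the coefficients of $G$ to the power $p^u$. If $a$ satisfies $(v,G)$, then $G^{[u]}(a_u,a_{u+v})=0$ for every $u$. In particular $a$ also satisfies the \emph{inverse} relation $(-v,G^{[-v]}(Y,X))$, whose offset is $-\om(v,G)$.

\begin{lemma}\label{lemma_chain}
Let $(v_1,G_1),\dots,(v_t,G_t)$ be relations, not necessarily distinct, of bidegree at most $(H,H)$. Suppose that the sum $\om$ of their offsets is nonzero. Then at most $2H^{2t}p^{\|\om\|}$ elements of $\F_q$ satisfy all of them.
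\end{lemma}

\begin{proof}
Put $u_j=v_1+\dots+v_j$ and $\lambda_j=\lambda(G_1)\cdots\lambda(G_j)$. Define $Q_1=G_1$ and
\[ Q_j(X,Y)=\operatorname{Res}_Z\bigl(Q_{j-1}(X,Z),\,G_j^{[u_{j-1}]}(Z,Y)\bigr).\]
The second argument is irreducible and involves both $Z$ and $Y$, while the first does not involve $Y$. Hence, by induction, $Q_j$ is nonzero and has bidegree at most $(H^j,H^j)$. It vanishes at $(a,a_{u_j})$ whenever $a$ satisfies all the relations.

We claim that every slanted factor of $Q_j$ has slope $\lambda_j$. Let $j\geq 2$ and let $(\xi,\eta)$ be a generic point of such a factor. Since $\xi$ and $\eta$ are transcendental, the leading coefficients in $Z$ do not vanish there. Thus there is a $\zeta$ with
\[ Q_{j-1}(\xi,\zeta)=G_j^{[u_{j-1}]}(\zeta,\eta)=0.\]
As $G_j$ is slanted, $\zeta$ is transcendental too. So $(\xi,\zeta)$ is a generic point of a slanted factor of $Q_{j-1}$. The claim follows by induction, using (\ref{slope}) in the field $k(\xi,\zeta,\eta)$.

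Choose an integer $e\equiv u_t\pmod n$ with $|e-\log_p\lambda_t|=\|\om\|$. Then $p^e\ne\lambda_t$ and $p^{|e|}\le H^tp^{\|\om\|}$. Each point $(a,a_{u_t})$ lies on the curve $Y=X^{p^e}$, which is to be read as $X=Y^{p^{-e}}$ if $e<0$. This curve has slope $p^e$, so it is not a component of $Q_t=0$. It therefore meets $Q_t=0$ in at most $2H^tp^{|e|}$ points.
\end{proof}

To apply Lemma \ref{lemma_chain} we need a short sum of offsets that is small but not zero. Later we shall sum over all possible choices of the relations, so the sum must also involve few distinct ones. The following lemma is proved in \S\ref{sec_tech}.

\begin{lemma}\label{lemma_circle}
Let $\Omega$ be a finite nonempty set of nonzero offsets of relations, and let $I\ge1$ be an integer. There are a subset $\Lambda\subset\Omega$ with $|\Lambda|\le\lceil\log_2n\rceil$, and integers $c_\om$ with $|c_\om|\le6I$, such that
\[ 0<\Bigl\|\sum_{\om\in\Lambda}c_\om\om\Bigr\|\le\max\Bigl(d,\frac n{I|\Omega|}\Bigr).\]
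\end{lemma}

\section{Initiation of the argument: selecting the rows}\label{sec_init}

\subsection{Blocks and levels}
Fix an integer $R\ge2$, depending only on $p$, such that
\begin{equation}\label{R_dfn}
p^{38/R}\le 11/10.
\end{equation}
Assume that $n$ is large, and put
\[ \nu=\lceil\log_2n\rceil,\qquad \ell=\lceil\sqrt n\,\rceil\,\nu,\qquad r=\lceil n/\ell\rceil.\]
The \emph{levels} are the numbers $s=1,R,R^2,\dots$, up to and including the first one that is at least $r$. To the level $s$ we attach the integer $g=g(s)=s\nu$. Since $s\le Rr$, at every level we have
\begin{equation}\label{g_bounds}
n^s\le p^g,\qquad g\le\ell/10,\qquad g\nu\le Rr\nu^2=O(\ell).
\end{equation}
The sum of all levels up to $s$ is at most $2s$.

Let $L$ be an integer with
\begin{equation}\label{L_range}
\max(d,3\ell)\le L\le n-\ell,
\end{equation}
and put $D=p^L$. Divide the integers in $[L,n-\ell)$ into consecutive \emph{blocks} of $\ell$ integers each, except that the last may be shorter. There are at most $r$ blocks.

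\subsection{The selection at one level}
The next proposition treats all but a fraction $1/R$ of a given family of blocks.

\begin{prop}\label{prop_select}
There is a constant $C_1=C_1(p,\del)\ge1$ such that the following holds for large $n$. Let $s$ be a level, let $g=g(s)$, and let $\Bcal$ be a family of at most $s$ blocks. Let $A\subset\F_q$ satisfy $|A|\ge p^{L+C_1\ell}$. Then there are $A'\subset A$ and $\Bcal'\subset\Bcal$ with
\[ |A'|\ge p^{-3g}|A|,\qquad|\Bcal'|\le s/R,\]
such that for each block $[i_0,i_1]\in\Bcal\setminus\Bcal'$ there are integers $u,v$ with
\[ i_0\le u\le i_1\le v\le u+L-2g\]
and the following properties.
\begin{enumerate}[(a)]
\item Let $w=v$, or let $w=u-1$ if $u>i_0$. Then every nonzero polynomial of bidegree at most $(D,p^g)$ vanishes at $(a,a_w)$ for at most $p^{-12g}|A|$ elements $a\in A'$.
\item The functions $a^ja_u^{j'}$ with $0\le j\le D$ and $0\le j'\le(\del+1)p^{v+g-u}$ span a subspace of $k^{A'}$ of dimension at most $Dp^{19g}$.
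\end{enumerate}
\end{prop}

\begin{proof}
Call an irreducible polynomial $G$, taken up to scalars, \emph{heavy at $w$} if it has bidegree at most $(D,p^g)$ and $G(a,a_w)=0$ for at least $p^{-14g}|A|$ elements $a\in A$. This depends only on $w$ modulo $n$. A heavy polynomial is slanted, because $a\mapsto a_w$ is injective and $p^{-14g}|A|>1$.

Two distinct polynomials that are heavy at $w$ have at most $2Dp^g$ common zeros. If there were $t=2p^{14g}$ of them, they would together account for at least $2|A|-t^2Dp^g$ elements of $A$. This exceeds $|A|$ when $C_1$ is large. Hence at most $p^{15g}$ polynomials are heavy at each position.

Say that the position $w$ is \emph{tied at $a$} if $G(a,a_w)=0$ for some $G$ that is heavy at $w$. Otherwise say that $w$ is \emph{free at $a$}. We discard two kinds of elements of $A$.

\emph{Elements of the first kind.} These are the $a$ for which, for some $w$, we have
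\[ G(a,a_w)=G'(a,a_{w+1})=0,\]
where $G$ is heavy at $w$, $G'$ is heavy at $w+1$, and $G\nmid G'(X,Y^p)$. By B\'ezout's theorem their number is at most $n\cdot p^{30g}\cdot2Dp^{g+1}=p^{L+O(\ell)}$.

Suppose that $a$ is not of the first kind, and that $w,w+1,\dots,w+j$ are all tied at $a$, by means of polynomials $G_0,\dots,G_j$. Then (\ref{slope_p}) gives $p^j\lambda(G_0)=\lambda(G_j)\le D$, and therefore
\begin{equation}\label{run}
\deg_XG_0\le Dp^{g-j}.
\end{equation}

\emph{Elements of the second kind.} Say that a block is \emph{obstructed at $a$} if it contains a position $w$ such that $w,w+1,\dots,w+L-2g$ are all tied at $a$. An element $a$ is of the second kind if it is not of the first kind and more than $s/R$ blocks are obstructed at $a$.

Let $a$ be such an element. By (\ref{run}), each obstructed block supplies a relation $(w,G)$ satisfied by $a$, where $w$ lies in the block and $G$ is heavy at $w$ and has bidegree at most $(p^{3g},p^{3g})$. The real number $w-\log_p\lambda(G)$ lies within $3g<\ell/2$ of $w$. It therefore lies in $(0,n)$, and any one value arises from at most two blocks. Thus the offsets of these relations form a set $\Omega$ of at least $s/(2R)$ nonzero elements.

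Apply Lemma \ref{lemma_circle} with $I=\lceil r/s\rceil$, so that $r\le Is\le(R+1)r$. We obtain at most $\nu$ heavy relations together with integer coefficients. On repeating each relation or its inverse as the coefficients prescribe, we get a list of $t\le6I\nu$ relations satisfied by $a$. The sum $\om$ of their offsets satisfies
\[ 0<\|\om\|\le\max(d,2Rn/r)\le d+2R\ell.\]
By Lemma \ref{lemma_chain}, the number of elements satisfying a given such list is at most
\[ 2p^{36gI\nu+d+2R\ell}=p^{d+O(\ell)},\]
since $gI\nu=Is\nu^2=O(\ell)$. By (\ref{g_bounds}), the number of choices for the heavy relations and their coefficients is at most
\[ \bigl(np^{15g}(12I+1)\bigr)^\nu=p^{O(\ell)}.\]
As $d\le L$, there are at most $p^{L+O(\ell)}$ elements of the second kind.

\emph{The remaining elements.} If $C_1$ is large, at least half of $A$ is of neither kind. Let $a$ be such an element, and let $[i_0,i_1]\in\Bcal$ be a block that is not obstructed at $a$. Let $v$ be the least position $\ge i_1$ that is free at $a$. Let $u$ be the least position in the block such that every position in $[u,v)$ is tied at $a$. Since the block is not obstructed, $v$ exists and $v\le u+L-2g$. If $u>i_0$, then $u-1$ is free at $a$.

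For each block in $\Bcal$, record either that it is obstructed or the pair $(u,v)$. There are at most $n^{2s}\le p^{2g}$ possible records. So one record is shared by a set $A'$ of at least $p^{-3g}|A|$ elements. Let $\Bcal'$ consist of the obstructed blocks in this record. Then $|\Bcal'|\le s/R$.

For (a), note that $w$ is free at every $a\in A'$, so heavy factors of the given polynomial contribute no zeros. There are at most $p^g$ other irreducible factors involving $Y$, and each contributes fewer than $p^{-14g}|A|$ zeros. The factors not involving $Y$ contribute at most $D$. The total is at most $p^{-13g}|A|+D\le p^{-12g}|A|$.

If $u=v$, then (b) follows by counting the functions. Suppose that $u<v$. Let $G$ be the product of all polynomials that are heavy at $u$ and have degree at most $Dp^{g+1-(v-u)}$ in $X$. By (\ref{run}), we have $G(a,a_u)=0$ for all $a\in A'$. The bidegree of $G$ is at most $(Dp^{17g-(v-u)},p^{16g})$. By (\ref{dim_curve}), the dimension in (b) is at most
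\[ (\del+2)Dp^{18g}+2Dp^{16g}\le Dp^{19g}.\qedhere\]
\end{proof}

\section{Multipliers and a Pl\"unnecke argument}\label{sec_mult}

In this section the row set $A$ does not contain $0$, so that multiplication by any $a_i$ is invertible on $k^A$. Since Proposition \ref{prop_select}(a) allows a few zeros, we need a notion of rank that survives the deletion of a few rows. For $0<\sig<1$, let $\rk_\sig M$ be the least rank of a matrix obtained from $M$ by deleting at most $\sig|A|$ rows. Clearly
\begin{equation}\label{robust_sum}
\rk_\sig(M+M')\ge\rk_\sig M-\rk M'.
\end{equation}

\begin{prop}\label{prop_mult}
Let $D,g\ge1$ and $w$ be integers. Let $M$ be a matrix with $\rk_\sig M\ge\rho>0$ and $\dim(\Pcal_D\col M)\le K$, where
\begin{equation}\label{mult_hyp}
\frac{2K^2}{\rho D}<\Bigl(\frac43\Bigr)^{g/2}.
\end{equation}
Suppose that every nonzero polynomial of bidegree at most $(D,p^g)$ vanishes at $(a,a_w)$ for at most $\sig|A|/2$ elements $a\in A$. Then there is a position $\mu$ with $w\le\mu<w+g$ such that
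\[ \rk_{\sig/(2g)}(z_\mu M)\ge\rho/8.\]
\end{prop}

\begin{proof}
Suppose not. Then we can delete at most $\sig|A|/2$ rows so that, on the set $A''$ of remaining rows, each of the $g$ matrices $z_\mu M$ has rank less than $\rho/8$. We work in $k^{A''}$. Let $W$ be the column space of the restriction of $M$, so that $\dim W\ge\rho$. For a subspace $V$ of $k^{A''}$ define
\[ \partial_\mu V=\dim(V+a_\mu V)-\dim V,\qquad
\Psi(V)=\frac1g\sum_{\mu=w}^{w+g-1}\partial_\mu V+\frac\rho{8K}\dim(\Pcal_DV)-\frac14\dim V.\]
For a fixed subspace $U$ the function $V\mapsto\dim(UV)$ is submodular, because $U(V+V')=UV+UV'$ and $U(V\cap V')\subset UV\cap UV'$. Hence
\begin{equation}\label{submod}
\Psi(V+V')+\Psi(V\cap V')\le\Psi(V)+\Psi(V').
\end{equation}
Also $\Psi(cV)=\Psi(V)$ for every nowhere vanishing function $c$.

Let $M_b$ be the column of $M$ indexed by $b$. The corresponding column of $z_\mu M$ is $(a_\mu-b_\mu)M_b$, which is congruent to $a_\mu M_b$ modulo $W$. Thus $\partial_\mu W<\rho/8$ for each $\mu$, and so $\Psi(W)<(\rho-\dim W)/4$. Choose a subspace $W_0\subset W$ for which $\Psi(W_0)$ is least. From $-\frac14\dim W_0\le\Psi(W_0)\le\Psi(W)$ we obtain
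\begin{equation}\label{codim}
\dim W-\dim W_0<\rho.
\end{equation}
In particular $W_0\ne0$.

Let $V$ be any subspace and let $c$ vanish nowhere. Then $c^{-1}(V\cap cW_0)\subset W$, so $\Psi(V\cap cW_0)\ge\Psi(cW_0)$ by minimality. By (\ref{submod}) it follows that $\Psi(V+cW_0)\le\Psi(V)$. Starting from $V=0$, we see that $\Psi(V)\le0$ whenever $V$ is a sum of spaces $cW_0$. For every such $V$, therefore,
\begin{equation}\label{Plunnecke}
\sum_\mu\partial_\mu V\le\frac g4\dim V,\qquad\dim(\Pcal_DV)\le\frac{2K}\rho\dim V.
\end{equation}

Put $h=\lceil g/2\rceil$. Starting from $V=W_0$, we replace $V$ by $V+a_\mu V$ a total of $h$ times, using a new position $\mu$ each time. At each step at least $g/2$ positions are unused. By (\ref{Plunnecke}), one of them has $\partial_\mu V\le\frac12\dim V$, and we choose it. The final space $V$ has $\dim V\le(3/2)^hK$. By (\ref{Plunnecke}) and (\ref{mult_hyp}),
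\[ \dim(\Pcal_DV)\le\frac{2K^2}\rho\Bigl(\frac32\Bigr)^h<D\,2^h.\]

Since $k$ is infinite, there is a $\xi\in W_0$ whose support contains the support of every element of $W_0$. Consider the monomials $X^j\prod_{\mu\in S}Y^{p^{\mu-w}}$, where $0\le j\le D$ and $S$ is a subset of the $h$ chosen positions. There are $(D+1)2^h$ of them, and they are distinct. Each of them, evaluated at $(a,a_w)$ and multiplied by $\xi$, lies in $\Pcal_DV$. Hence some nonzero linear combination $G$ of these monomials satisfies $G(a,a_w)\xi(a)=0$ for all $a\in A''$.

The bidegree of $G$ is at most $(D,p^g)$, so the support of $\xi$ has at most $\sig|A|/2$ elements. Delete these rows as well. This annihilates $W_0$, so by (\ref{codim}) the remaining part of $M$ has rank less than $\rho$. We have deleted at most $\sig|A|$ rows in all, which contradicts $\rk_\sig M\ge\rho$.
\end{proof}

\section{Conclusion of the argument}\label{sec_conclude}

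We now prove Theorem \ref{thm_main}. We may assume that $n$ is large, since for bounded $n$ the hypothesis (\ref{hyp}) cannot hold once $C$ is large. After passing to subsets of size at least $m/3$, we may assume that $A$ and $B$ are disjoint and that $0\notin A$. Let $L$ be the largest integer with
\[ p^{L+(C_1+1)\ell}\le m/3.\]
If $C$ is large, then (\ref{L_range}) follows from (\ref{hyp}) and $m\le q$. Since $\ell=O(\sqrt n\log n)$, it suffices to prove that
\begin{equation}\label{goal}
\rk T\ge p^{L-\ell}.
\end{equation}

\subsection{Descending through the levels}
At the top level $s$, let $A^{(s)}=A$ and let $\Bcal^{(s)}$ be the family of all blocks. Given $A^{(s)}$ and $\Bcal^{(s)}$, apply Proposition \ref{prop_select} at level $s$, and call the output $A^{(s/R)}$ and $\Bcal^{(s/R)}$. We say that the blocks in $\Bcal^{(s)}\setminus\Bcal^{(s/R)}$ have level $s$. After level $1$ no blocks remain, and we call the remaining set of rows $A_*$. For each level $s$,
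\begin{equation}\label{density}
|A_*|\ge p^{-6g(s)}|A^{(s)}|.
\end{equation}
By (\ref{g_bounds}) the total loss is at most a factor $p^\ell$. So all these sets have at least $p^{L+C_1\ell}$ elements, as the proposition requires.

Each block $[i_0,i_1]$ now has a level and a pair $(u,v)$. We call $[i_0,u-1]$ its \emph{head}, which may be empty, and $[u,i_1]$ its \emph{tail}. Its \emph{sites} are the one or two positions $w$ in Proposition \ref{prop_select}(a). At most $s$ blocks have level $s$. Hence the blocks of level at most $s$ have at most $4s$ sites in all.

\subsection{Ascending through the levels}
From now on all matrices are restricted to $A_*\times B$. For each site $w$ of a block of level $s$ we shall choose a multiplier $z_\mu$ with $w\le\mu<w+g(s)$. We take the levels in increasing order.

At any stage, let $j$ be the number of multipliers chosen so far, and let $\Pi$ be the product of $z_0z_L$ with these multipliers. Let $J$ be the union of $[0,L)$ and the tails of the blocks at all completed levels. Put
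\[ M=\Pi\sum_{i\in J}f_i,\qquad\sig_j=\tfrac12(2n)^{-j}.\]
We claim that the choices can be made so that, after each level is completed,
\begin{equation}\label{invariant}
\rk_{\sig_j}M\ge p^{L-1}16^{-j}.
\end{equation}
At the start $M=P$ and $j=0$, and (\ref{invariant}) follows from Lemma \ref{lemma_main_term}.

Consider a level $s$, and put $g=g(s)$. If no block has level $s$ there is nothing to do, so assume that there is one. Throughout this level $j\le4s$.

\emph{Inserting the multipliers.} We apply Proposition \ref{prop_mult} at each site of level $s$ in turn, keeping $J$ fixed. Each application increases $j$ by one and divides our lower bound for $\rk_{\sig_j}M$ by $8$, since $\sig_j/(2g)\ge\sig_{j+1}$. So the current lower bound always satisfies
\[ \rho\ge p^{L-1}16^{-4s}.\]
We must check the hypotheses of the proposition.

By Proposition \ref{prop_select}(a) and (\ref{density}), the polynomials in question have at most $p^{-6g}|A_*|$ zeros. This is at most $\sig_j|A_*|/2$, because $p^{6g}\ge n^{6s}\ge4(2n)^{4s}$.

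Next, let $U$ be the span of all subproducts of the functions $a_\mu$, taken over the factors $z_\mu$ of $\Pi$. Then $\dim U\le2^{4s+2}$. Each tail contained in $J$ belongs to a block of level at most $s/R$, and the multiplier at the site $v$ of that block is a factor of $\Pi$. There are at most $s$ such tails. By Lemma \ref{lemma_clear} and Proposition \ref{prop_select}(b), each contributes at most $Dp^{19g/R}\dim U$ to the dimension of $\Pcal_D\col M$. By Lemma \ref{lemma_main_term}, the interval $[0,L)$ contributes at most $(\del+4)D\dim U$. We may therefore take
\[ K=2^{4s+2}(s+\del+4)Dp^{19g/R}.\]
By (\ref{R_dfn}), there is a constant $c=c(p,\del)$ such that
\[ \frac{2K^2}{\rho D}\le c^s\Bigl(\frac{11}{10}\Bigr)^g.\]
Since $g=s\nu$ and $11/10<(4/3)^{1/2}$, this gives (\ref{mult_hyp}) for large $n$.

\emph{Adding the tails.} At least one multiplier has been inserted at this level, and each cost a factor $8$ rather than $16$. So we now have $\rk_{\sig_j}M\ge2p^{L-1}16^{-j}$. Enlarge $J$ by the tails of level $s$. For such a tail $[u,i_1]$, the multiplier $z_\mu$ at the site $v$ satisfies $\mu\ge i_1$ and $\mu-u\le L-g$. By Lemma \ref{lemma_clear}, the matrix $M$ changes by a matrix of rank at most
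\[ s\,2^{4s+2}(\del+2)p^{L-g}\le p^{L-1}16^{-4s},\]
where we have used that $p^g\ge n^s$ and that $n$ is large. By (\ref{robust_sum}), the bound (\ref{invariant}) holds again. This proves the claim.

\subsection{The remaining terms}
When all levels are completed, we have $j\le4Rr=O(\ell/\nu^2)$. Hence (\ref{invariant}) gives $\rk M\ge p^{L-o(\ell)}$ as $n\to\infty$.

The indices in $[0,n)\setminus J$ are those in the heads and those in $[n-\ell,n)$. For a nonempty head $[i_0,u-1]$, the multiplier $z_\mu$ at the site $u-1$ satisfies $u-1\le\mu\le i_0+2\ell$. For $[n-\ell,n)$ we use the factor $z_0=z_n$ of $\Pi$. Lemma \ref{lemma_clear} now gives
\[ \rk(\Pi T-M)\le(r+1)2^{j+2}(\del+2)p^{2\ell}=p^{2\ell+o(\ell)}.\]
Since $L\ge3\ell$, we conclude that
\[ 2^{j+2}\rk T\ge\rk(\Pi T)\ge p^{L-o(\ell)}.\]
This proves (\ref{goal}), and with it Theorem \ref{thm_main}.

\subsection{The role of the levels}
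The two passes through the levels run in opposite directions, for different reasons. Rows are selected from the top down, so that the losses incurred after level $s$ are small compared with the threshold $p^{-12g(s)}$ in Proposition \ref{prop_select}(a). Multipliers are selected from the bottom up, so that a gap of length about $L-g(s)$ is absorbed while the main term has lost only a factor $2^{O(s)}$. The two passes fit together because of the balance in the proof of Proposition \ref{prop_select}. Relations at level $s$ are $s$ times as costly to compose as those at level $1$, but when there are about $s$ of them, their offsets fill the circle $s$ times as fast.

\subsection{Proof of Corollaries \ref{cor_matrix}, \ref{cor_Ramsey} and \ref{cor_sum}}
For Corollary \ref{cor_matrix}, let $n$ be the least prime with $p^n\ge N$, so that $n=O(\log N)$. Take any $N$ rows and $N$ columns of $T_f(\F_q,\F_q)$, where $f=1/(X-Y)$. If (\ref{hyp}) holds we apply Theorem \ref{thm_main}. If it fails, then the asserted lower bound is zero for a suitable implied constant.

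For Corollary \ref{cor_Ramsey}, the clique is the one constructed after Theorem \ref{thm_main}. A complete bipartite subgraph of $\Gamma_n$ or of its complement gives a submatrix of rank at most $1$. On the other hand, (\ref{hyp}) forces the rank to be at least $2^d\ge2$.

For Corollary \ref{cor_sum}, Theorem \ref{thm_main} gives an integer $m_0=p^{O(\sqrt n\log n)}$ such that every $m_0\times m_0$ submatrix of $T$ has rank at least $3$. Let $x(a,b)$ denote the summands, rotated so that their sum is real and nonnegative. A matrix of rank at least $3$ is not the sum of a function of $a$ and a function of $b$. Each $m_0\times m_0$ submatrix therefore contains rows $a,a'$ and columns $b,b'$ with
\[ T(a,b)-T(a,b')-T(a',b)+T(a',b')\ne0.\]
Then $x(a,b)\overline{x(a,b')}\,\overline{x(a',b)}\,x(a',b')$ is a nonnegative multiple of a nontrivial $p$-th root of unity. So one of these four summands has real part at most $1-c_p$, where $c_p>0$ depends only on $p$. On averaging over all $m_0\times m_0$ submatrices, we find that the sum is at most $(1-c_pm_0^{-2})|A||B|$.

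\subsection{Proof of the technical lemmas}\label{sec_tech}

\begin{proof}[Proof of Lemma \ref{lemma_main_term}]
The entries of $P$ are the values of the polynomial
\[ P(X,Y)=\sum_{i=0}^{L-1}F(X,Y)^{p^i}(X-Y)^{D+1-p^i},\]
which has degree at most $(\del+2)D$ in each variable. This gives the first assertion. Since $|A|$ and $|B|$ exceed this degree, the rank of $P$ equals the rank of the coefficient matrix of $P(X,Y)$. The latter is unchanged by translating the variables. It does not increase if we apply the Hasse derivative of order $p$ in $X$. Let $Q$ be this derivative.

The terms with $i\ge2$ are $X-Y$ times a $p^2$-th power, so they contribute nothing to $Q$. The term $i=0$ contributes a multiple of $(X-Y)^D$. Put $e=D+1-2p$. The term $i=1$ contributes
\[ \binom{D+1-p}{p}F^p(X-Y)^e\]
plus a multiple of $(X-Y)^{e+p}$. By Lucas's theorem, the binomial coefficient is $-1$ modulo $p$. Choose $c\in k$ with $F(c,c)\ne0$. Then the homogeneous part of lowest degree of $Q(c+X,c+Y)$ is a nonzero constant times $(X-Y)^e$.

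Let $S$ be the set of $i$ such that $p\nmid\binom ei$. For $i,i'\in S$, the coefficient of $X^iY^{e-i'}$ in $Q(c+X,c+Y)$ is zero when $i<i'$ and nonzero when $i=i'$. Hence the rank is at least $|S|$. The base $p$ digits of $e$ are $1,p-2,p-1,\dots,p-1$, so that $|S|=2(p-1)p^{L-2}\ge p^{L-1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_circle}]
Put $\nu=\lceil\log_2n\rceil$, and call a set \emph{dissociated} if its subset sums are distinct. If $\Omega$ has a dissociated subset $\Lambda$ of size $\nu$, then two of its subset sums lie within $n/2^\nu\le1\le d$ of each other, and we take their difference.

Otherwise let $\Lambda$ be a maximal dissociated subset, so that $|\Lambda|<\nu$. Every element of $\Omega$ is then a combination of elements of $\Lambda$ with coefficients in $\{0,\pm1\}$. Let $\Sigma$ be the set of sums of at most $3I$ elements of $\Omega\cup(-\Omega)$, including $0$. It suffices to find two distinct elements of $\Sigma$ within the required distance.

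Suppose first that $\Sigma$ is the whole group generated by $\Omega$. This group is then finite, so each offset in $\Omega$ is rational. Now if $\lambda$ and $\log_p\lambda$ are both rational, then $\log_p\lambda$ is an integer. Thus $\Sigma$ is a nontrivial subgroup of $\Z/n\Z$. It contains $0$ and a proper divisor of $n$, and these are at distance at most $d$.

In the remaining case, the Cayley graph of the group with respect to $\Omega\cup(-\Omega)$ contains a geodesic $0=x_0,x_1,\dots,x_{3I}$. The sets $x_{3i}+\Omega$, for $0\le i<I$, are disjoint and lie in $\Sigma$. Hence $|\Sigma|\ge\max(2,I|\Omega|)$, and two distinct elements of $\Sigma$ lie within $n/(I|\Omega|)$ of each other.
\end{proof}

\section{Appendix}\label{sec_appendix}

\subsection{What character sums give for ranks}\label{sec_Fourier}
An $m\times m$ matrix of rank $\rho$ over $\F_p$ has at most $p^\rho$ distinct rows. It therefore has a constant submatrix with at least $mp^{-\rho}$ rows and $m/p$ columns. For $f=1/(X-Y)$ and disjoint sets of size $m$, the bound (\ref{Weil}) then gives $p^\rho\ge m^2/(4pq)$. Any Ramsey bound can be used in the same way, but this route never yields more than $\rho\gg\log m$. Theorem \ref{thm_main} thus says more than this argument does even when $m$ is well above $q^{1/2}$.

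\subsection{Evenly spaced multipliers}
Let $\Pi$ be the product of the $z_\mu$ for which $\mu$ is a multiple of $\lceil\sqrt n\,\rceil$ and $0<\mu<n+\lceil\sqrt n\,\rceil$. By Lemma \ref{lemma_clear}, for disjoint $A,B$ the matrix $\Pi T$ has rank $p^{O(\sqrt n)}$. It has exactly the same zero entries as $T$. So although $T$ has almost full rank on every large rectangle, its zero pattern is that of a matrix over $\F_q$ of rank $q^{o(1)}$. The exponent $\sqrt n$ comes from balancing the number of multipliers against the gaps between them, and it is the natural limit of our method. We expect that for prime $n$ the cliques of $\Gamma_n$ in fact have size polynomial in $n$, but we have no approach to this.

\end{document}
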